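\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\wt}{\widetilde}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Tors}{Tors}

\begin{document}

\title[Analytic Torsion on Stratified Spaces]
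{The Metric Anomaly of Analytic Torsion and a Cheeger-M\"uller Theorem on Stratified Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the Ray-Singer metric of a compact smoothly stratified space of arbitrary depth with the Reidemeister metric of its intersection cohomology sheaf. For iterated wedge metrics with totally geodesic strata, the logarithm of their quotient is a sum over the even-dimensional strata of integrals of the Euler form against an invariant of the link. No Witt condition, acyclicity, spectral gap or isospectrality of the links is assumed. If all strata have odd dimension, the Cheeger-M\"uller theorem holds without correction. An example with two-dimensional edges shows that otherwise the quotient can take every positive value.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Ray-Singer torsion of compact spaces with iterated conical singularities. Near each of its points such a space $X$ is a product $\R^b\times C(L)$, where $C(L)$ is the cone over a compact link $L$, and the metric is modelled on
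\[
dy^2+dr^2+r^2\kappa .
\]
The link $(L,\kappa)$ may be singular in the same way, and the number of iterations is the depth of $X$. An isolated conical singularity is the case where $b=0$ and $L$ is smooth.

On a closed manifold the analytic torsion of \cite{RS} equals the Reidemeister torsion, by the theorems of Cheeger \cite{Ch1} and M\"uller \cite{Mu1,Mu2}. Bismut and Zhang \cite{BZ} found the correction for general Hermitian metrics, and boundaries are treated in \cite{Lue,Vi,BM}. Dar \cite{Dar} introduced an intersection R-torsion for pseudomanifolds. Whether the Cheeger-M\"uller theorem has an analogue on stratified spaces is stated as an open problem in \cite{MaV}.

The known results concern depth one. For isolated singularities in odd dimension, M\"uller and Vertman \cite{MV} proved that the Ray-Singer metric is unchanged by deformations that fix the metric of the link, provided that the Gau\ss-Bonnet operator is essentially self-adjoint. They also identified the contribution of a cone point with a spectral invariant $\Tors$ of the link. Comparison theorems for isolated singularities were then proved by Ludwig \cite{Lud} and, without the Witt condition, by Hartmann and Spreafico \cite{HS1}; the correction term is shown to be nonzero for a torus in \cite{HS2}. For an odd-dimensional edge with smooth isospectral links, Mazzeo and Vertman \cite{MaV} proved invariance of the Ray-Singer metric among even metrics. Albin, Rochon and Sher \cite{ARS} proved a Cheeger-M\"uller theorem for odd-dimensional edges with smooth acyclic links, assuming evenness and a spectral gap. In higher depth, trace asymptotics are available under spectral conditions on the links \cite{AG,HLV}, but we know of no anomaly formula or comparison theorem.

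We prove that in any depth and dimension
\begin{equation}\label{intro}
\log\frac{\|\cdot\|^{RS}}{\|\cdot\|^{R}}=\sum_{\dim S\ \mathrm{even}}\int_S\tau_S\,e(TS).
\end{equation}
The sum runs over the strata of $X$, $e(TS)$ is the Euler form, and $\tau_S(y)$ depends only on the link at $y$. The formula contains the invariance theorem of \cite{MV}, with the self-adjointness hypothesis removed. When all strata are odd-dimensional it is an exact Cheeger-M\"uller theorem.

We do not construct a heat kernel. The Hilbert complex does not change when the metric changes by a bounded factor, an observation familiar from Lipschitz manifolds \cite{Hi}. Together with finite propagation speed \cite{CGT} and rescaling, this yields the meromorphic continuation of the zeta functions, in the spirit of the singular asymptotics of \cite{BS}. We identify the anomaly by extending Gilkey's counting of indices \cite{Gi} to a singular stratum. The difference of the two sides of \eqref{intro} is then invariant under cutting and pasting, and it vanishes by the surgery relation of \cite{KKNO}. The gluing argument uses a deformation of the Mayer-Vietoris complex. It owes its outline to Vishik \cite{Vi} and Lesch \cite{Le}, and the comparison of locally isometric spaces goes back to \cite{BFK}. The smooth theorem of \cite{BZ} starts our induction.

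Some limits should be stated. Our Reidemeister metric is defined from the sheaf of $L^2$-forms, and we do not compare it with the chain-level definitions of \cite{Dar,HS1}. As in the smooth case, its definition requires unimodularity. We treat non-unimodular bundles only when all strata are odd-dimensional. For singular links $\tau_S$ is given by a recursion, not by a closed spectral formula.

Section \ref{s2} contains the definitions and the results. Section \ref{s3} treats the zeta functions, and Section \ref{s4} sets up the induction over the depth. In Section \ref{s5} we determine the metric anomaly, and in Section \ref{s6} we finish the proof of \eqref{intro}. Section \ref{s7} deals with arbitrary flat bundles and with sharpness.

\section{Preliminaries and statement of main results}\label{s2}

\subsection{Stratified Spaces and Admissible Metrics}

Let $X$ be a compact smoothly stratified space in the sense of \cite[\S2]{ALMP}, with dense regular part $X_\reg$ of dimension $m$. We allow strata of codimension one and assume no orientability. Strata are connected, and the components of $X_\reg$ count as strata. Put $C(L)=[0,\infty)\times L/\{0\}\times L$, let $C_R(L)$ be the part where $r<R$, and let $\Sigma L$ be the suspension of $L$. We use the following standard facts.

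A singular stratum $S$ has a tubular neighborhood, with retraction $\pi$ and radial function $r$, which is a bundle of cones over a compact stratified link $L$. The transition maps between its \emph{charts} $V\times C_R(L)$ have the form $(y,r,u)\mapsto(y,r,\varphi_y(u))$, with a smooth family of isomorphisms $\varphi_y$ of $L$. Points of $S$ have depth $\operatorname{depth}L+1$, and regular points have depth $0$. The strata of maximal depth are closed manifolds. A function is \emph{controlled} if it is smooth on the strata and, near each stratum, constant on the fibers of $\pi$. Controlled partitions of unity exist.

Replacing all cones by cylinders resolves $X$ to a compact manifold with corners $\wt X$. Likewise each stratum $S$ is the interior of a compact manifold with corners $\wt S$. Near a corner of $\wt X$, iterated charts give coordinates $(y_1,r_1,\dots,y_j,r_j,u)$, and the wedge cotangent bundle is spanned by
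\[
dy_1,\ dr_1,\ r_1dy_2,\ r_1dr_2,\ \dots,\ r_1\cdots r_j\,du .
\]
Let $E$ be a flat complex vector bundle on $X_\reg$, or equivalently on $\wt X$. A \emph{wedge metric} is a pair $G=(g,h)$ of metrics on the wedge tangent bundle and on $E$, both smooth on $\wt X$.

\begin{defn}\label{adm}
A pair $(g,h)$ of smooth symmetric, respectively Hermitian, forms on these bundles is \emph{admissible} if in each chart of each singular stratum $S$, locally over $L_\reg$,
\begin{equation}\label{admissible}
g=g_S+a(y)\,dr^2+r^2\kappa_y+q .
\end{equation}
Here $g_S$ is a tensor on $S$ and $\kappa_y$ is a tensor on $L_\reg$. The components of $q$ in the frame $dy,dr,r\,du$ are $O(r)$, and its $dy\,dy$ components are $O(r^2)$. An admissible wedge metric is called an \emph{admissible metric}.
\end{defn}

The last condition says that $S$ is totally geodesic. The product-type and even metrics of \cite{ARS} are admissible. For isolated singularities, so are all metrics $dr^2+r^2\kappa(r)$ with $\kappa$ smooth up to $r=0$. Admissible pairs form a Fr\'echet space which is a module over the controlled functions. Hence admissible metrics exist, form a convex set, and can be patched by controlled partitions of unity. By continuity of the conditions at the corners, $g_S$ and $\kappa_y$ are admissible on the closure of $S$ and on $L$. For a regular stratum we put $g_S=g$.

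\subsection{Analytic Torsion and Reidemeister Torsion}

Let $d$ be the maximal extension of the exterior derivative in $L^2\Omega^*(X_\reg,E)$, and let $H^*_{(2)}(X)$ be its cohomology. Put $D=d+d^*$ and $\Delta=D^2$. Let $\Pi$ be the projection onto $\ker D$, and let $N$ be the degree operator. For a graded vector space put $\Det H=\bigotimes_k(\Lambda^{\max}H^k)^{(-1)^{k+1}}$. The line $\Det(X)=\Det H^*_{(2)}(X)$ carries the metric $|\cdot|_{L^2}$ defined by harmonic forms.

\begin{thm}\label{zeta}
For every wedge metric, $\Delta$ has discrete spectrum, and in each degree $\zeta(s,\Delta_k)$ extends meromorphically to $\C$.
\end{thm}

Discreteness is known \cite{Ch2,AC}. Put
\[
\theta(z)=\sum_k(-1)^kk\,\zeta(z/2,\Delta_k),\qquad \|\cdot\|^{RS}=T\,|\cdot|_{L^2},
\]
where $\log T$ is the coefficient of $z$ in the Laurent expansion of $\theta$ at $0$. If $\theta$ is regular at $0$, this is the usual definition.

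The forms $\omega$ for which $\omega$ and $d\omega$ are locally square integrable on $X$ form a complex $\mathscr L$ of fine sheaves, with hypercohomology $H^*_{(2)}(X)$. By Lemma \ref{summable} its cohomology along a singular stratum $S$ is a graded flat bundle $\mathscr H_S$, with fibers
\begin{equation}\label{stalk}
\mathscr H^q_{S,y}=H^q_{(2)}(L_y)\ \text{ if } q<\tfrac12(\dim L_y+1),\qquad \mathscr H^q_{S,y}=0\ \text{ otherwise.}
\end{equation}
On a regular stratum $\mathscr H_S=E$. Thus $\mathscr L$ is a middle perversity intersection complex \cite{Ch2,CGM}.

A \emph{unimodular structure} $\nu$ is a choice of a parallel metric $\nu_S$ on each flat line bundle $\Det\mathscr H_S$. Suppose that $\det E$ has a parallel metric. Then $\nu$ exists if the singularities are isolated, or if all links are acyclic. It also exists if $E$ extends to a flat bundle on $X$, which is the setting of \cite{Dar}, because integral intersection cohomology provides parallel lattices.

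Filtering $X$ by the dimension of the strata, and $\mathscr L|_S$ by truncation, gives isomorphisms
\[
\Det(X)\cong\bigotimes_S\Det H^*(\wt S,\partial\wt S;\mathscr H_S)
\cong\bigotimes_S\bigotimes_\sigma(\Det\mathscr H_{S,\sigma})^{(-1)^{\dim\sigma}},
\]
canonical up to sign. Here $\sigma$ runs over the simplices of a smooth triangulation of $\wt S$ that do not lie in $\partial\wt S$. The metric induced by $\nu$ is the \emph{Reidemeister metric} $\|\cdot\|^R$. It does not depend on the triangulations, since this holds for the classical Reidemeister metric of each pair $(\wt S,\partial\wt S)$ \cite{Mi}.

\subsection{The Comparison Formula}

Fix an admissible metric and a unimodular structure. Let $e(TS)$ be the Euler density of $g_S$. It is zero if $\dim S$ is odd, and it is the counting measure if $S$ is a point. We define functions $\tau_S$ by recursion on the depth.

\begin{defn}\label{tau}
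On a regular stratum let $\tau_S=\log(|\cdot|_h/\nu_S)$, the quotient being taken on $\Det E$. Let $y$ be a point of a singular stratum $S$, with link $L$. The \emph{link data} at $y$ are the metric $\kappa_y/a(y)$ and the restriction $h_y$ of $h$ to the link at $r=0$. A chart at $y$ induces a flat bundle and a unimodular structure on $\Sigma L$, with $\nu_S(y)$ at both tips. Choose an admissible metric on $\Sigma L$ that equals $(dr^2+r^2\kappa_y/a(y),h_y)$ near both tips, and put
\[
\tau_S(y)=\frac12\Big(\log\frac{\|\cdot\|^{RS}_{\Sigma L}}{\|\cdot\|^R_{\Sigma L}}-\sum_{S'}\int_{S'}\tau_{S'}\,e(TS')\Big).
\]
The sum is over the strata of $\Sigma L$ other than the tips.
\end{defn}

\begin{thm}\label{main}
Let $X$ be a compact smoothly stratified space, $E$ a flat bundle on $X_\reg$ with a unimodular structure, and $G$ an admissible metric. Then $\tau_S$ is independent of the choices in Definition \ref{tau}, and both $\tau_S$ and $e(TS)$ are smooth on $\wt S$. The function $\theta$ is holomorphic at $0$, and
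\begin{equation}\label{formula}
\log\frac{\|\cdot\|^{RS}}{\|\cdot\|^R}=\sum_{\dim S\ \mathrm{even}}\int_S\tau_S\,e(TS).
\end{equation}
\end{thm}

\begin{cor}\label{invariance}
In this setting the Ray-Singer metric depends only on $g_S$ and the link data along the even-dimensional singular strata, and, if $m$ is even, on $G|_{X_\reg}$. In particular, for isolated singularities in odd dimension it is invariant under all deformations that fix the link data.
\end{cor}

The last statement is the invariance theorem of \cite{MV} without essential self-adjointness. When no even-dimensional strata occur, we can also dispense with unimodularity. Let $E'$ be the dual of $E$, twisted by the orientation bundle of $X_\reg$.

\begin{thm}\label{odd}
Suppose that all strata of $X$ have odd dimension, and let $E$ be any flat bundle on $X_\reg$.
\begin{enumerate}
\item For admissible metrics $\theta$ is holomorphic at $0$, and $\|\cdot\|^{RS}$ does not depend on the metric.
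\item If $E$ has a unimodular structure, then $\|\cdot\|^{RS}=\|\cdot\|^R$.
\item The bundle $E\oplus E'$ always has a unimodular structure. Poincar\'e duality identifies its determinant line with $\Det(X)^{\otimes2}$, and its Reidemeister metric with the square of the Ray-Singer metric of $E$.
\end{enumerate}
\end{thm}

For closed manifolds, part (3) is due to Farber and Turaev \cite{FT}. In depth one with acyclic links, $\|\cdot\|^R$ is the Reidemeister metric of $(\wt X,\partial\wt X)$. For unitary $E$, part (2) is then the formula of \cite{ARS}, without evenness or a spectral gap. Finally, neither the correction term nor the geodesic condition can be removed.

\begin{prop}\label{sharp}
\textup{(1)} There is an acyclic unitary line bundle on the regular part of $S^2\times\Sigma T^2$ for which $T$ takes every positive value on admissible metrics.

\textup{(2)} Formula \eqref{formula} fails if $O(r^2)$ is replaced by $O(r)$ in Definition \ref{adm}.
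\end{prop}

\section{Zeta Functions on Stratified Spaces}\label{s3}

\subsection{Summability}

A Hilbert complex \cite{BL} is \emph{summable} if $(1+D^2)^{-1/2}$ lies in a Schatten class $\mathfrak S^p$ with $p<\infty$. Its Green operator $K$ is the inverse of $d\colon(\ker d)^\perp\to\ran d$, extended by zero, so that $dK+Kd=1-\Pi$. The next lemma follows Cheeger's separation of variables \cite{Ch2}.

\begin{lemma}\label{summable}
The maximal complex of a wedge metric on $X$ is summable. So are those of $V\times C_R(L)$ and $V\times L$, for a cube $V$ and a compact stratified $L$. The cohomology of $V\times C_R(L)$ is given by \eqref{stalk}, through pullback from $L$.
\end{lemma}

\begin{proof}
Summability is equivalent to the existence of operators $K,K'$ in some $\mathfrak S^p$ with $dK+Kd=1-K'$ on $\dom d$. In one direction take the Green operator. In the other, a closed $\omega$ in the spectral subspace $|D|\le\lambda$ satisfies $\|\omega\|\le\lambda\|K\omega\|+\|K'\omega\|$, so such forms span a space of dimension $O(\lambda^p)$. The nonzero spectrum on the remaining forms is the same.

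Summability is therefore invariant under quasi-isometries. It is also local: given local operators $K_i$, take $K=\sum\psi_iK_i\phi_i$, with a controlled partition of unity $\phi_i$ and cutoffs $\psi_i=1$ on $\operatorname{supp}\phi_i$. It passes to products. Indeed the maximal complex of a product is the tensor product of the maximal complexes, because compactly supported product forms are a core for the adjoints of both.

By induction it remains to treat $C_1(L)$ for a summable $L$ of dimension $n$, with the metric $dr^2+r^2\kappa$ and with $h$ independent of $r$. Write $L^2_w=L^2((0,1),r^wdr)$. On $L^2_w$ the operator $\partial_r$ has a right inverse $J_w$ of Hilbert-Schmidt norm at most $1$, namely $\int_0^r$ if $w\le0$ and $-\int_r^1$ if $w>0$.

The eigenforms of $L$ lie in $\dom d\cap\dom d^*$. Testing against them splits the maximal complex of the cone into blocks with maximal domains. Put $w=n-2q$. A harmonic $q$-form gives the block $\partial_r\colon L^2_w\to L^2_w$. This map is onto, and it has a kernel exactly when $w>-1$. A coexact $q$-form with eigenvalue $\mu^2$ gives the block
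\begin{equation}\label{block}
L^2_w\to L^2_w\oplus L^2_{w-2}\to L^2_{w-2},\qquad a_0\mapsto(a_0',\mu a_0),\quad(a_1,a_2)\mapsto a_2'-\mu a_1 .
\end{equation}
This block is exact. The first map is inverted on its range by $a_2/\mu$, which differs from $J_wa_1$ by an operator of rank at most one. The second map has the right inverses $a\mapsto(-a/\mu,0)$ and $a\mapsto(0,J_{w-2}a)$. So the Green operator of the block has norm at most $1/\mu$ and Hilbert-Schmidt norm bounded uniformly in $\mu$. If $\sum\mu^{-p}<\infty$, the Green operator of the cone therefore lies in $\mathfrak S^{p+2}$. The harmonic blocks give \eqref{stalk}.
\end{proof}

\subsection{The Truncated Ray-Singer Metric}

Fix an even real function $f$ with $f(0)=1$ whose Fourier transform is smooth and compactly supported. Its Mellin transform $M(z)=\int_0^\infty t^{z-1}f(t)\,dt$ is meromorphic on $\C$. After rescaling the argument of $f$ we may assume that
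\begin{equation}\label{norm}
zM(z)=1+O(z^2).
\end{equation}
For a summable complex and $\e>0$ define a metric on its determinant line by
\[
\log\|\cdot\|_\e=\log|\cdot|_{L^2}+\int_\e^\infty\Str\big(N(f(tD)-\Pi)\big)\frac{dt}t-\Str(N\Pi)\log\e .
\]

\begin{lemma}\label{smooth}
Let a summable complex carry graded inner products $\langle A\,\cdot,\cdot\rangle$, where $A$ is positive and invertible and depends smoothly, in operator norm, on finitely many parameters. Then $f(tD)$ is smooth in trace norm in the parameters and in $t>0$. If a dot denotes a parameter derivative and $\alpha=A^{-1}\dot A$, then
\begin{equation}\label{variation}
\big(\Str Nf(tD)\big)^{\textstyle\cdot}=\frac t2\,\partial_t\Str(\alpha f(tD)),\qquad
\big(\log\|\cdot\|_\e\big)^{\textstyle\cdot}=-\frac12\Str(\alpha f(\e D)).
\end{equation}
\end{lemma}

\begin{proof}
The orthogonal projections $Q$ and $P$ onto the fixed subspaces $\ker d$ and $\ran d$ are smooth in operator norm. If $K_0$ is the Green operator of one fixed inner product, then $K=(1-Q)K_0P$. Hence $\Gamma=K+K^*$ is smooth in $\mathfrak S^p$, and so is
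\[
(D-\lambda)^{-1}=\Gamma(1-\lambda\Gamma)^{-1}-\lambda^{-1}\Pi,\qquad\lambda\notin\R .
\]
On the lines $\operatorname{Im}\lambda=\pm1$ all parameter derivatives grow at most polynomially. Write $f(t\lambda)=(\lambda-2i)^{-j}f_1(\lambda)$ with $j\ge p$. The function $f_1$ is entire and decays rapidly on horizontal strips, so Cauchy's formula makes $f_1(D)$ smooth in operator norm. This proves the first claim.

For the derivative we may take $A$ affine in the parameter. The nonzero spectrum contributes $\sum(-1)^{k+1}f(t\mu)$ to $\Str Nf(tD)$. Here $\mu^2$ runs over the eigenvalues of the form $\|d\omega\|^2$ with respect to the quotient norm on $k$-forms modulo $\ker d$. Along an analytic branch with unit coexact eigenform $\omega$,
\[
2\dot\mu/\mu=\mu^{-2}\langle\alpha\,d\omega,d\omega\rangle-\langle\alpha\omega,\omega\rangle .
\]
The right side is bounded by $2\|\alpha\|$, so we may differentiate termwise. This gives the first identity, which is that of \cite{RS}. The second follows by integration in $t$, since $(\log|\cdot|_{L^2})^{\textstyle\cdot}=-\frac12\Str(\alpha\Pi)$.
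\end{proof}

We also use \emph{finite propagation speed}. Bounded Lipschitz functions $\phi$ preserve $\dom d$, and by duality $\dom d^*$, and $\|[D,\phi]\|\le\operatorname{Lip}\phi$. So the domain of $D$ is defined by local conditions, and the usual energy estimate shows that $e^{isD}$ propagates with speed at most one. By Fourier inversion, if $\alpha$ is a bundle endomorphism, $\Tr(\alpha f(tD))$ depends only on the data within distance $O(t)$ of $\operatorname{supp}\alpha$, as in \cite{CGT}. The same holds, with the same constant, if we add to $D$ a bounded self-adjoint operator that commutes with multiplication by functions.

\subsection{Rescaling at a Stratum}\label{rescale}

Fix a radial function $\psi\ge0$ on $\R^b$, supported in the unit ball, with $\int\psi=1$. Fix a cutoff $\beta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In a chart with $V\subset\R^b$ put
\begin{equation}\label{Lambda}
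\Lambda(\eta,\xi,u)=(y_0+\delta\eta,\delta\xi,u),\qquad G^\delta=(\delta^{-2}\Lambda^*g,\Lambda^*h).
\end{equation}
In wedge frames the coefficients of $G^\delta$ are those of $G$, evaluated at $\Lambda(\eta,\xi,u)$. Hence $G^\delta$ is smooth in $(y_0,\delta)$ up to $\delta=0$, and $G^0$ is invariant under translations of $\eta$.

We transfer these metrics to the compact model
\[
Y=T^b\times\Sigma L,\qquad T^b=(\R/8\Z)^b,
\]
where a neighborhood of one tip is identified with $C_7(L)$. Let $\sigma\colon\R/8\Z\to\R$ be smooth and odd, with $\sigma(\eta)=\eta$ for $|\eta|\le2$, and apply it to each coordinate. For a tensor $A$ on $\R^b\times C(L)$ put $A^\flat=\beta(\xi/3)\sigma^*A$. Extend $G^0$ from $\{\xi\le6\}$ to a translation invariant metric $\widehat G$ on $Y$, by patching with a fixed product metric. For small $\delta\ge0$,
\[
G^\delta_Y=\widehat G+(G^\delta-G^0)^\flat
\]
is a smooth family of wedge metrics on $Y$, equal to $G^\delta$ where $|\eta_i|<2$ and $\xi<3$. It is admissible if $G$ is. At a regular point the variable $\xi$ is absent and $Y=T^m$.

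\begin{prop}\label{mellin}
Let a wedge metric, and a smooth endomorphism $\alpha$ of the bundle of $E$-valued wedge forms, depend smoothly on parameters. Suppose that all points of $\operatorname{supp}\alpha\subset X$ have depth at most $k$. Then
\[
\int_0^\e t^{z-1}\Tr(\alpha f(tD))\,dt
\]
extends meromorphically to $\C$, with values in the smooth functions of the parameters. Its poles lie at integers and have order at most $k+1$.
\end{prop}

\begin{proof}
By Lemma \ref{smooth}, changing $\e$ adds an entire function that is smooth in the parameters. We induct on $k$. By a partition of unity we may assume that $\alpha$ is supported in $\{r<\delta_0\}$ in one chart, with $\delta_0$ small. Put $\beta_1(\xi)=-\xi\beta'(\xi)$. On $\operatorname{supp}\alpha$ we have, for $\delta_1<\delta_0$ and all $\delta>0$,
\[
1=\beta(r/\delta_1)+\int_{\delta_1}^{\delta_0}\beta_1(r/\delta)\frac{d\delta}\delta,\qquad
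1=\delta^{-b}\int\psi\Big(\frac{y-y_0}\delta\Big)dy_0 .
\]
Let $D_Y$ be the operator of $G^\delta_Y$, and put
\[
u_0(y_0,\delta,s)=\Tr\big(\psi\beta\,\Lambda^*\alpha\,f(sD_Y)\big),\qquad
u_1(y_0,\delta,s)=\Tr\big(\psi\beta_1\,\Lambda^*\alpha\,f(sD_Y)\big).
\]
Choose $s_0>0$ so small that for $s\le s_0$ these traces depend only on the region where $G^\delta_Y=G^\delta$. With $\delta_1=t/s_0$ we obtain
\[
\Tr(\alpha f(tD))=\delta_1^{-b}\int u_0(y_0,\delta_1,s_0)\,dy_0+\int_{\delta_1}^{\delta_0}\delta^{-b}\int u_1(y_0,\delta,t/\delta)\,dy_0\,\frac{d\delta}\delta .
\]
By summability $u_1=O(s^{-p})$ uniformly. So for large $\operatorname{Re}z$ the Mellin transform over $(0,s_0\delta_0)$ equals
\[
\int_0^{\delta_0}\delta^{z-b-1}\int\Big[s_0^z\,u_0(y_0,\delta,s_0)+\int_0^{s_0}s^{z-1}u_1(y_0,\delta,s)\,ds\Big]dy_0\,d\delta .
\]
The first term in the bracket is smooth up to $\delta=0$, by Lemma \ref{smooth}. The second is absent at a regular point. Otherwise $\psi\beta_1$ is supported in depth less than $k$, and we apply the inductive hypothesis on $Y$, with $(y_0,\delta)$ as extra parameters. Thus the bracket is meromorphic in $z$ and smooth in $\delta\in[0,\delta_0]$. Its Taylor expansion in $\delta$ gives the continuation, and raises the order of the poles by at most one.
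\end{proof}

\begin{proof}[Proof of Theorem \ref{zeta}]
Discreteness follows from Lemma \ref{summable}. With $|D|^{-z}=0$ on $\ker D$, we have
\begin{multline}\label{zetaM}
M(z)\Tr(\alpha|D|^{-z})=\int_0^\e t^{z-1}\Tr(\alpha f(tD))\,dt-\frac{\e^z}z\Tr(\alpha\Pi)\\
+\int_\e^\infty t^{z-1}\Tr\big(\alpha(f(tD)-\Pi)\big)dt .
\end{multline}
The last integral is entire. Take for $\alpha$ the projection onto $k$-forms.
\end{proof}

\section{The Comparison Defect}\label{s4}

It is convenient to keep track of possible poles of $\theta$. Let $\mathbb L$ be the space of Laurent series at $z=0$, modulo those that vanish at $0$. On spaces of bounded depth only a finite-dimensional part of $\mathbb L$ occurs. On that part, multiplication by $\delta^z$ is invertible and polynomial in $\log\delta$, and it fixes the constants. Let $\chi(X)=\Str\Pi$, and define
\[
\fc(X,G)=\frac1z\Big(\theta(z)+\Str(N\Pi)-\frac m2\chi(X)\Big)+\log\frac{|\cdot|_{L^2}}{\|\cdot\|^R}\ \in\mathbb L .
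\]
Its constant term is the left side of \eqref{formula}.

\begin{lemma}\label{defect}
\textup{(1)} The defect $\fc$ is smooth in families of wedge metrics. Its derivative in a direction $v$ depends only on the germ of the data along $\operatorname{supp}v$.

\textup{(2)} We have $\fc(X,\delta^2g,h)=\delta^z\fc(X,g,h)$.

\textup{(3)} If $B$ is a closed manifold with trivial coefficients, then for product metrics
$\fc(B\times X)=\chi(B)\fc(X)+\chi(X)\fc(B)$.
\end{lemma}

\begin{proof}
By \eqref{zetaM} and \eqref{norm},
\begin{equation}\label{ceps}
\fc=\log\frac{\|\cdot\|_\e}{\|\cdot\|^R}+\frac1{zM(z)}\int_0^\e t^{z-1}\Str(Nf(tD))\,dt-\frac{m\chi(X)}{2z}.
\end{equation}
This is smooth by Lemma \ref{smooth} and Proposition \ref{mellin}. Using \eqref{variation} and integrating by parts, we find
\[
\dot\fc=-\frac1{2M(z)}\int_0^\e t^{z-1}\Str(\alpha f(tD))\,dt .
\]
Here $\alpha$ is a bundle endomorphism supported in $\operatorname{supp}v$, and $\e$ is arbitrary. Finite propagation speed gives (1).

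Under scaling, $\theta$ is multiplied by $\delta^z$, and $\log|\cdot|_{L^2}$ increases by $(\Str N\Pi-\frac m2\chi(X))\log\delta$. This gives (2).

Finally, $\Str(Ne^{-t\Delta})$ on the product is $\chi(B)\Str_X(Ne^{-t\Delta})+\chi(X)\Str_B(Ne^{-t\Delta})$. The $L^2$-metrics obey the corresponding rule under the K\"unneth isomorphism. So do the Reidemeister metrics, by the product formula on each stratum. This gives (3).
\end{proof}

\begin{lemma}\label{euler}
The Levi-Civita connection of an admissible metric extends smoothly to the wedge tangent bundle over $\wt X$, and depends smoothly on parameters. Consequently $e(TS)$ is smooth on $\wt S$ for each stratum $S$.
\end{lemma}

\begin{proof}
Let $e_A$ be a wedge frame and $W$ a coordinate vector field. The coefficient $g(\nabla_We_A,e_B)$ is a smooth function divided by a monomial in the $r_i$. It therefore suffices to show that it is bounded near the interior points of each boundary hypersurface.

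There we use the frame $\partial_y,\partial_r,r^{-1}\partial_u$. In Koszul's formula, terms of order $r^{-1}$ can only come from $r^{-1}\partial_u\,g(W,e_B)$ and from the bracket $[\partial_r,r^{-1}\partial_u]=-r^{-2}\partial_u$. By \eqref{admissible}, at $r=0$ the function $g(W,e_B)$ does not depend on $u$, and $r^{-1}\partial_u$ is orthogonal to $\partial_y$ and $\partial_r$. This leaves the case where $W=\partial_r$ and both $e_A$ and $e_B$ are tangent to the link, in which the two singular terms cancel. For the last claim apply this to the closure of $S$.
\end{proof}

Whenever the functions $\tau_S$ are defined, put
\[
\Phi(X,G)=\fc(X,G)-\sum_S\int_S\tau_S\,e(TS)\ \in\mathbb L .
\]
Theorem \ref{main} follows from the statement below, which we prove by induction on $k$.

\medskip
\noindent$(\mathrm H_k)$\quad\emph{On spaces of depth at most $k$, the $\tau_S$ are well defined and depend smoothly on the link data, and $\Phi=0$.}
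\medskip

For $k=0$, Theorems 0.1 and 0.2 of \cite{BZ} give
\[
\log\frac{\|\cdot\|^{RS}}{\|\cdot\|^R}=\int_X\log\frac{|\cdot|_h}\nu\;e(TX)
\]
on every closed manifold. So the constant term of $\Phi$ vanishes for all metrics. By Lemma \ref{defect}(2) the constant term of $\delta^z\Phi$ vanishes for all $\delta$, whence $\Phi=0$.

From now on let $k\ge1$ and assume $(\mathrm H_{k-1})$. Note that the link data are smooth on $\wt S$, because near a corner $\kappa_y$ and $a(y)$ contain the same factor $(r_1\cdots r_{j-1})^2$. Hence smooth dependence on the link data implies that $\tau_S$ is smooth on $\wt S$. For $X$ of depth $k$, let $\Phi^\circ$ be defined like $\Phi$, but omitting the strata of depth $k$.

\begin{lemma}\label{step}
\textup{(1)} The derivative of $\Phi^\circ$ vanishes on admissible variations supported away from the strata of depth $k$.

\textup{(2)} On strata of depth $k$ the function $\tau_S$ is well defined and depends smoothly on the link data.

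\textup{(3)} If $L$ has depth $k-1$, then $\Phi(\Sigma L)=0$ for each admissible metric that has the same form $(a\,dr^2+r^2\kappa,h_L)$ near both tips, with $a,\kappa,h_L$ independent of $r$.
\end{lemma}

\begin{proof}
By a controlled partition of unity, we may assume in (1) that the variation is supported near one point of depth $j<k$. Transplant a neighborhood of this point to the model $T^b\times\Sigma L$, or to $T^m$, which has depth $j$. The derivatives of $\fc$ and of the integrals are local. On the model their difference vanishes by $(\mathrm H_{k-1})$.

Two metrics on $\Sigma L$ that agree near the tips are joined by a segment, so by (1) they have the same $\Phi^\circ$. A reparametrization of the suspension variable that multiplies $r$ by a constant near the tips preserves admissibility and $\Phi^\circ$. It changes $(a,\kappa)$ to a multiple. Hence $\Phi^\circ$ depends only on $\kappa/a$ and $h_L$. In particular it is scale invariant, so $\delta^z\Phi^\circ=\Phi^\circ$ and $\Phi^\circ$ has no pole. By definition it then equals $2\tau$. It is smooth in parameters by Lemmas \ref{defect} and \ref{euler}. This proves (2) and (3).
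\end{proof}

Thus $\Phi$ is defined in depth at most $k$. Write $\dot\Phi(G;v)$ for its derivative along an admissible variation $v$. It has the following properties.
\begin{enumerate}
\item[(P1)] $\Phi$ is smooth in families. The derivative $\dot\Phi(G;v)$ is linear in $v$ and depends only on the germ of the data along $\operatorname{supp}v$, up to isomorphism and constant rescaling of radial functions. It vanishes if $\operatorname{supp}v$ contains no point of depth $k$.
\item[(P2)] $\Phi(X,\delta^2g,h)=\delta^z\Phi(X,g,h)$.
\item[(P3)] $\Phi(B\times X)=\chi(B)\Phi(X)$ for product metrics, if $B$ is a closed manifold.
\end{enumerate}
For (P3) we used $\fc(B)=0$ and the multiplicativity of the Euler form. A linear functional on a Fr\'echet space that is smooth along smooth curves is continuous \cite[2.11]{KM}. So $\dot\Phi(G;\cdot)$ commutes with integration over compact families of variations.

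\section{Metric Anomaly along the Strata}\label{s5}

We show that $\Phi$ does not depend on the metric. Let $S$ be a stratum of depth $k$ and dimension $b$, with link $L$. Recall that $S$ is a closed manifold.

\begin{prop}\label{vertical}
Let $v$ be an admissible variation, supported near $S$, that does not change $g_S$. Then $\dot\Phi(G;v)=0$.
\end{prop}

\begin{proof}
\emph{Step 1: localization.} Put $\psi_{y_0,\delta}(y)=\psi(\exp_{y_0}^{-1}(y)/\delta)$, where $\exp$ refers to $g_S$, and let
\[
w(y,\delta)=\delta^{-b}\int_S\psi_{y_0,\delta}(y)\,dy_0 ,
\]
with $dy_0$ the Riemannian volume. The function $w$ is smooth up to $\delta=0$, where it equals $1$. By (P1) we may replace $v$ by $\beta(r/\delta)v$ for any small $\delta$. Hence
\begin{equation}\label{loc}
\dot\Phi(G;v)=\delta^{z}\,\delta^{-b}\int_SF(y_0,\delta)\,dy_0,
\end{equation}
where $F(y_0,\delta)=\delta^{-z}\dot\Phi\big(G;\psi_{y_0,\delta}\,\beta(r/\delta)\,w^{-1}v\big)$.

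Rescale as in Section \ref{rescale}, with $y_0+\delta\eta$ replaced by $\exp_{y_0}(\delta\eta)$ and with $\eta$ referring to an orthonormal frame. Let $v^\delta$ be obtained from $w^{-1}v$ as $G^\delta$ is from $G$. By (P1) and (P2),
\[
F(y_0,\delta)=\dot\Phi\big(G^\delta_Y;\psi\beta\,(v^\delta)^\flat\big).
\]
So $F$ is smooth up to $\delta=0$. We take $\widehat G$ to be the product of the flat metric $|d\eta|^2$ and a metric on $\Sigma L$.

\emph{Step 2: counting indices.} Fix $y_0$. The Taylor coefficients of $G^\delta$ and $v^\delta$ at $\delta=0$ are polynomial in $\eta$. Split the coefficients of $\delta^j$ into pieces $G_{j,\gamma}$ and $v_{j,\gamma}$, $\gamma\in\mathbb N_0^b$, where $\gamma_i$ counts the factors $\eta_i$ and $d\eta_i$. Each piece is admissible, being a linear combination of pullbacks of the coefficient under diagonal scalings of $\eta$.

Consider a term in the coefficient of $\delta^j$ that contains $\xi^l$, in the wedge frame, and $i$ factors $d\eta$. It has degree at most $j-l$ in $\eta$, so $|\gamma|\le j-l+i$. By Definition \ref{adm} we have $l\ge i$, unless the term comes from $g_S$. In normal coordinates $g_S$ contributes nothing for $j=1$, and it has $|\gamma|=j+2$ for $j\ge2$. Therefore:
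\begin{itemize}
\item For $j\ge1$, the nonzero $G_{j,\gamma}$ satisfy $|\gamma|\le2j$. Equality holds only for the quadratic term of $g_S$, which is linear in the curvature tensor $R$ of $S$ at $y_0$.
\item The nonzero $v_{j,\gamma}$ satisfy $|\gamma|\le j$, because $v$ does not change $g_S$. So $|\gamma|=2j$ holds only for the leading term $v^0$, which is a variation of the normal cone.
\end{itemize}

Write $G^\delta_Y$ and $v^\delta$ as Taylor polynomials of degree $b$ plus $\delta^{b+1}$ times smooth remainders, and treat the powers of $\delta$ as independent parameters. By (P1), $F$ is, up to $O(\delta^{b+1})$, a linear combination of terms
\begin{equation}\label{term}
\delta^{J}\,\partial_{t_1}\cdots\partial_{t_n}\Big|_{t=0}\dot\Phi\Big(\widehat G+\sum_{a=1}^nt_aG^\flat_{j_a,\gamma_a};\,\psi\beta\,v^\flat_{j_0,\gamma_0}\Big),\qquad J=\sum_{a=0}^nj_a\le b .
\end{equation}
Put $\gamma=\gamma_0+\dots+\gamma_n$. The reflection $\eta_i\mapsto-\eta_i$ preserves $\widehat G$ and $\psi$, so \eqref{term} vanishes if $\gamma_i$ is odd.

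It also vanishes if $\gamma_i=0$. In that case the metric in \eqref{term} is a product on $Y=S^1\times Y'$, where $S^1$ is the $i$-th circle. Averaging the variation over the rotations of $S^1$ does not change $\dot\Phi$. The averaged variation is pulled back from $Y'$, and $\Phi(S^1\times Y')=0$ by (P3).

A nonzero term thus has $2b\le|\gamma|\le2J\le2b$. So $J=b$, and the term involves only $v^0$ and $R$. We conclude that, uniformly in $y_0$,
\begin{equation}\label{P}
F(y_0,\delta)=\delta^bP(R)+O(\delta^{b+1}).
\end{equation}
Here $P=0$ if $b$ is odd. If $b$ is even, $P$ is a homogeneous polynomial of degree $b/2$ in $R$. Its coefficients depend only on $v^0$ and on the normal cone at $y_0$, with its bundle and unimodular structure.

\emph{Step 3: $P=0$.} Let $b$ be even. The polynomial $P$ is $O(b)$-invariant, by (P1) and because $\psi$ is radial. By the case $\gamma_i=0$ above, it vanishes on the curvature tensor of any product with a line. Gilkey's theorem \cite[\S2.4]{Gi} states that an invariant of weight $b$ in dimension $b$ which vanishes on such products is a multiple of the Euler density. Hence $P$ is a multiple of the Pfaffian of $R$.

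To find the multiple, take the product of the round sphere $S^b$ with $\Sigma L$. Give $\Sigma L$ a reflection invariant metric that agrees with the given normal cone near the tips. Apply the variation $v^0$, cut off radially, at one tip. By symmetry, $\dot\Phi$ is half of its value for the same variation at both tips. That value is zero by (P3) and Lemma \ref{step}(3). Multiplying \eqref{loc} by $\delta^{-z}$ and using \eqref{P}, we get $\int_{S^b}P(R)=0$. Since $\chi(S^b)=2$, it follows that $P=0$.

Returning to $X$, equations \eqref{loc} and \eqref{P} give $\dot\Phi(G;v)=\delta^zO(\delta)$. Let $\delta\to0$.
\end{proof}

\begin{prop}\label{independent}
On a space of depth $k$, $\Phi$ does not depend on the admissible metric.
\end{prop}

\begin{proof}
By convexity, (P1) and Proposition \ref{vertical}, $\Phi$ is a function of the metrics $g_S$ on the strata of depth $k$. It remains to vary one $g_S$, by a tensor $\dot g_S$ supported in a small ball $V\subset S$. We may compute with any admissible metric inducing the given $g_S$. Choose one that is, over $V$ and near $S$, the product of $g_S$ and a fixed cone. The variation is induced by $v=\beta(r/\delta)\pi^*\dot g_S$.

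By (P1) we may transplant to $S^b\times\Sigma L$, with a reflection invariant product metric for which $S^b$ contains $V$ isometrically. Then $2\dot\Phi(G;v)$ is the derivative for the same variation at both tips. This variation agrees near the tips with the pullback of $\dot g_S$ to the whole product. So it has the same derivative as that pullback, which is zero by (P3) and Lemma \ref{step}(3).
\end{proof}

We write $\Phi(X)$ from now on.

\section{Cutting and Pasting}\label{s6}

\subsection{Mapping Cones}

Let $\phi\colon C\to C'$ be a bounded chain map of summable Hilbert complexes. For $u\ge0$ let $\mathcal C_u=C\oplus C'[-1]$, with differential $d_u(a,b)=(da,u\phi a-db)$. Its operator $D_u$ is a bounded perturbation of $D_0$, so $\mathcal C_u$ is summable. The exact sequence $0\to C'[-1]\to\mathcal C_u\to C\to0$ identifies $\Det H(\mathcal C_u)$ with $\Det H(\mathcal C_0)$. Let $P'$ be the projection onto $C'[-1]$.

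\begin{lemma}\label{cone}
For $0\ne\fs\in\Det H(\mathcal C_0)$, the function $u\mapsto\log\|\fs\|_{\e,\mathcal C_u}$ is continuous on $[0,\infty)$. For $u>0$ its derivative is $-u^{-1}\big(\Str(P'f(\e D_u))\pm\chi(C')\big)$, with a universal sign.
\end{lemma}

\begin{proof}
The map $(a,b)\mapsto(a,b/u)$ identifies $\mathcal C_u$ with $\mathcal C_1$, where the inner product on $C'$ is multiplied by $u^2$. It multiplies $\fs$ by $u^{\pm\chi(C')}$. So the derivative is given by \eqref{variation}.

For continuity at $0$, let $H,H'$ be the harmonic spaces of $C,C'$. Let $K'$ and $\Pi'$ be the Green operator and harmonic projection of $C'$. Give $H_u=H\oplus H'[-1]$ the differential $(a,b)\mapsto(0,u\Pi'\phi a)$. Then $j_u(a,b)=(a,b+uK'\phi a)$ is a chain map $H_u\to\mathcal C_u$. It respects the two exact sequences and induces the Hodge isomorphisms at their ends. Hence it induces the above identification of determinant lines.

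For small $u$, let $V_u\subset\mathcal C_u$ be the spectral subcomplex of the eigenvalues that tend to $0$. The projection of $j_u$ to $V_u$ is continuous in $u$ and is the identity at $u=0$. So it is an isomorphism of complexes, and the norm of $\fs$ in $\Det V_u\cong\Det H(\mathcal C_u)$ is continuous at $u=0$.

The logarithm of this norm is $\log|\fs|_{L^2}-\Str_{V_u}(N\log|D_u|)$, where zero eigenvalues are omitted. Its difference from $\log\|\fs\|_\e$ is therefore a signed sum over the eigenvalues $\mu$ of $|D_u|$. An eigenvalue in $V_u$ contributes $\log\mu+\int_\e^\infty f(t\mu)\,dt/t$ if $\mu>0$, and $-\log\e$ if $\mu=0$. By \eqref{norm} this is a continuous function of $\mu\ge0$. The other eigenvalues contribute $\int_\e^\infty f(t\mu)\,dt/t$, and this series converges uniformly in $u$.
\end{proof}

\subsection{Additivity}

Consider four stratified spaces $X_{ij}=A_i\cup_ZB_j$, $i,j\in\{1,2\}$. They are glued along the same compact stratified space $Z$, which has a collar $Z\times(-2,2)$. Suppose that the flat bundles, unimodular structures and admissible metrics are given on the pieces $A_i$ and $B_j$, and are the same products on all collars. We call a quantity depending on $(i,j)$ \emph{negligible} if its sum with the signs $(-1)^{i+j}$ is zero. For example, a quantity that depends on only one index is negligible.

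\begin{prop}\label{additive}
The defect $\fc(X_{ij})$ is negligible. In depth at most $k$, so is $\Phi(X_{ij})$.
\end{prop}

\begin{proof}
The integrals in $\Phi$ are additive, so it suffices to treat $\fc$. Let $x$ be the collar coordinate, extended by constants, and put $U_-=\{x<1\}$, $U_+=\{x>-1\}$ and $U_0=U_-\cap U_+$. Let $\mathcal K^0,\mathcal K^1,\mathcal K^2$ be the maximal complexes of $X_{ij}$, $U_-\sqcup U_+$ and $U_0$. They are summable by Lemma \ref{summable} and the patching in its proof. Let $\rho_0\colon\mathcal K^0\to\mathcal K^1$ be restriction, and $\rho_1\colon\mathcal K^1\to\mathcal K^2$ the difference of the restrictions. Denote by $\mathcal K(s,u)$ the total complex, with differential $(-1)^pd+s\rho_0+u\rho_1$ on $\mathcal K^p$.

Fix a small $\e$. Let $\alpha$ be multiplication by a function of $p$ and of the form degree. Split $\Str(\alpha f(tD))$ on $\mathcal K(s,u)$ into its parts over $x<0$ and $x>0$. By finite propagation speed, for $t\le\e$ and all $s,u$, the first part depends only on $i$ and the second only on $j$. So all these supertraces are negligible. Taking $s=u=0$, we see that the Euler characteristics of the $\mathcal K^p$ are negligible, and so are the last two terms of \eqref{ceps}. It remains to prove that $\log(\|\cdot\|_\e/\|\cdot\|^R)$ is negligible.

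The Mayer-Vietoris sequence defines, up to sign, an element
\[
\fs\in\Det(X_{ij})\otimes\Det(U_-)^{-1}\otimes\Det(U_+)^{-1}\otimes\Det(U_0)=\Det H(\mathcal K(0,0)).
\]
By the K\"unneth formula, the $L^2$-cohomology of each $U$ is the hypercohomology of $\mathscr L$ on its closure. We define its Reidemeister metric as before, from the intersections of the pairs $(\wt S,\partial\wt S)$ with that closure. Choosing triangulations in which these are subcomplexes, we see that $\fs$ has Reidemeister norm $1$. The metrics on the last three factors depend on at most one index. The shifts in degree change $\log\|\cdot\|_\e$ by Euler characteristics times $\log\e$. So it suffices to show that $\log\|\fs\|_{\e,\mathcal K(0,0)}$ is negligible.

Apply Lemma \ref{cone} to $\rho_1$, to pass from $\mathcal K(0,0)$ to $\mathcal K(0,1)$. Then apply it to $\rho_0$, as a map into the cone of $\rho_1$, to pass to $\mathcal K(1,1)$. Along both paths the derivative is negligible. The complex $\mathcal K(1,1)$ is acyclic, and $\fs$ has become $\pm1\in\Det(0)=\C$. Multiplication by $u^{-p}$ on $\mathcal K^p$ identifies $\mathcal K(u,u)$ with $\mathcal K(1,1)$. So by \eqref{variation} the $u$-derivative of $\log\|1\|_{\e,\mathcal K(u,u)}$ is negligible too.

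We finish by showing that $\log\|1\|_{\e,\mathcal K(u,u)}\to0$ as $u\to\infty$. A partition of unity in $x$ gives the usual \v Cech contraction $\mathfrak h$ of $\rho=\rho_0+\rho_1$. It is bounded and preserves the domains. If $d_u$ is the differential of $\mathcal K(u,u)$, then $d_u\mathfrak h+\mathfrak hd_u=u+\mathfrak b$, where $\mathfrak b$ is bounded and independent of $u$. For closed $\omega\in\dom d_u^*$ this yields
\[
(u-\|\mathfrak b\|)\,\|\omega\|\le\|\mathfrak h\|\,\|d_u^*\omega\| .
\]
So $|D|\ge cu$ for large $u$, with $c>0$. Since $D$ differs from its value at $u=0$ by an operator of norm $O(u)$, its eigenvalue counting function is polynomially bounded in the eigenvalue and in $u$. The rapid decay of $f$ now gives $\int_\e^\infty\Str(Nf(tD))\,dt/t\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Lemma \ref{step} it remains to show that $\Phi(X)=0$ for $X$ of depth $k$. By Proposition \ref{independent} we may choose the metrics freely, so that Proposition \ref{additive} applies to each cut below.

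Let $B$ be the union of the strata of depth $k$, and write $X=X_0\cup_ZU$, where $U=\{r\le r_0\}$ is a tubular neighborhood of $B$. Cutting two copies of $X$ along $Z$ and regluing gives
\[
2\Phi(X)=\Phi(X_0\cup_ZX_0)+\Phi(U\cup_ZU).
\]
The first double has depth less than $k$, so it contributes zero. For the second we may assume that $B$ is connected, of dimension $b$. Then $U\cup_ZU$ is a bundle over $B$ with fiber $\Sigma L$.

For a closed manifold $B'$ with a smooth map to $B$, let $\varphi(B')$ be the value of $\Phi$ on the pulled back bundle, with the pulled back $E$ and $\nu$. If all these data are pulled back from the fiber $\Sigma L$, the value is $\chi(B')\Phi(\Sigma L)=0$, by (P3) and Lemma \ref{step}(3).

Take a handle decomposition of $B\times[0,1]$, starting from the empty set. The boundaries of the successive stages map to $B$, and they lead from $\emptyset$ to $B\sqcup B$ by surgeries. Over each handle the bundle is trivial, and $E$ and $\nu$ are pulled back from the fiber. Handles of index $0$ or $b+1$ add or remove a sphere, and so do not change $\varphi$.

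A handle of any other index $j$ changes $B'=B_0\cup(S^{j-1}\times D^{b+1-j})$ to $B''=B_0\cup(D^j\times S^{b-j})$. Take $B_0$ and $S^{j-1}\times D^{b+1-j}$ as the left pieces, and $S^{j-1}\times D^{b+1-j}$ and $D^j\times S^{b-j}$ as the right pieces. Proposition \ref{additive}, applied to the bundles over these pieces, gives
\[
\varphi(B')+\Phi(S^b\times\Sigma L)=\varphi(B'')+\Phi(S^{j-1}\times S^{b+1-j}\times\Sigma L).
\]
Both product terms vanish. Hence $2\varphi(B)=\varphi(\emptyset)=0$, and $\Phi(X)=0$. This proves $(\mathrm H_k)$, and with it Theorem \ref{main} and Corollary \ref{invariance}. \qed

\begin{remark}
The vanishing of the polar part of $\Phi$ also gives
\[
\theta(0)=\sum_k(-1)^k\Big(\frac m2-k\Big)\dim H^k_{(2)}(X).
\]
\end{remark}

\section{Arbitrary Flat Bundles and Sharpness}\label{s7}

\begin{proof}[Proof of Theorem \ref{odd}]
Part (2) is a special case of Theorem \ref{main}.

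For (1), define $\fc$ using any fixed metric on $\Det(X)$ in place of $\|\cdot\|^R$, and put $\Phi=\fc$. We show $\dot\Phi=0$ by induction on the depth, within the class of spaces whose strata are all odd-dimensional. This class contains the local models $T^b\times\Sigma L$ and $S^b\times\Sigma L$ of its members. In depth zero the constant term of $\fc$ is independent of the metric by \cite[Theorem 0.1]{BZ}. Scaling then shows that $\fc$ has no pole.

In the inductive step, (P1) and (P2) hold as before. Lemma \ref{defect}(3) shows that $\dot\Phi$ vanishes on product variations of $B\times Y'$ whenever $B$ is a closed odd-dimensional manifold. Since $b$ is odd, Step 3 of Proposition \ref{vertical} is not needed, and the proofs of Propositions \ref{vertical} and \ref{independent} use nothing else. So $\fc$ is independent of the metric. By scaling it has no pole, so $\theta$ is holomorphic at $0$.

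For (3), note that each link $L$ has odd dimension $n$ and only odd-dimensional strata. We first check that the minimal and maximal extensions of $d$ agree on $X$ and on its links, as in \cite{Ch2}. By induction, locality and the product rule, it suffices to approximate the elements of each block in Lemma \ref{summable} by elements that vanish near $r=0$. In a harmonic block $w=n-2q$ is odd. So the solutions $1$ and $r^{-w}$ of $\partial_r$ and of its adjoint are not both in $L^2_w$, and no boundary condition arises at $0$. In \eqref{block}, an element $a_0$ of the domain lies in $L^2_{w-2}$, so the cutoffs $(1-\beta(r/\delta))a_0$ converge in graph norm. An element $(a_1,a_2)$ is the sum of the image of $a_0=a_2/\mu$ and a multiple of $dr$, and on the latter radial cutoffs commute with $d$.

The Hodge star therefore intertwines $\Delta_k$ for $E$ with $\Delta_{m-k}$ for $E'$. As $m$ is odd, it identifies the two determinant lines and their Ray-Singer metrics. The same duality on the link, combined with \eqref{stalk}, identifies the line $\Det\mathscr H_{S,y}$ of $E\oplus E'$ with $\Det H^*_{(2)}(L_y,E)$. This identification is parallel, up to sign. By (1) the Ray-Singer metric on the latter line does not depend on the link data, so it is parallel along $S$. On $X_\reg$ the line $\det(E\oplus E')$ has its natural parallel metric. This gives a unimodular structure, and (3) follows from (2).
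\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $L$ be a closed oriented manifold of even dimension with an acyclic unitary bundle. Let $g_0$ be a metric on $C_1(L)$ that is conical near the tip and a product near the boundary. By \cite[\S2]{MV} its analytic torsion, for either absolute or relative boundary conditions, satisfies $\log T=\Tors(L)$. Moreover $\Tors(L)\to0$ when the metric of $L$ is scaled down to zero. For a surface,
\[
\Tors(L)=\frac12\frac d{ds}\Big|_{s=0}\sum_\mu\Big[\big(\sqrt{\mu^2+1/4}+\tfrac12\big)^{-s}-\big(\sqrt{\mu^2+1/4}-\tfrac12\big)^{-s}\Big],
\]
where $\mu^2$ runs over the eigenvalues on functions and the sum is continued analytically.

Splitting the forms on the double $\Sigma L$ into even and odd parts gives $\log T(\Sigma L)=2\Tors(L)$. The Reidemeister torsion of $\Sigma L$ is a power of that of $L$, which is trivial in even dimension. The regular part of $\Sigma L$ is odd-dimensional. Hence $\tau=\Tors(L)$.

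Now let $L=\R^2/\Z^2$, with the unitary line bundle for which $\mu=2\pi|n+\vartheta|$, $n\in\Z^2$, where $\vartheta\notin\Z^2$. As $\vartheta\to0$, the contribution of $n=0$ tends to $-\infty$. The contribution of the other $n$ stays bounded, as one sees by expanding in powers of $(\mu^2+1/4)^{-1/2}$ and applying Poisson summation to the first term. Fix $\vartheta$ with $\Tors(L)\ne0$. Then $\tau$ is a nonconstant function of the size of the torus.

On $S^2\times\Sigma L$ we may thus choose an admissible metric for which $\tau_S$ is not constant along one of the two edges $S\cong S^2$. Replace $g_S$ by $e^{2\phi}g_S$, keeping the link data and the other edge fixed. The right side of \eqref{formula} changes by $\frac1{2\pi}\int_S\tau_S\,\Delta\phi$, which can be any real number. The bundle is acyclic, so $\|\cdot\|^{RS}$ is the number $T$. This proves (1).

For (2), regard the boundary components of $[\frac12,1]\times T^2$ as strata whose link is a point, and take trivial coefficients and a flat metric on $T^2$. The metric $dx^2+x^2g^{T^2}$ satisfies Definition \ref{adm}, except that its $dy\,dy$ error is only $O(r)$. The right side of \eqref{formula} vanishes both for this metric and for the product metric, since the boundary is flat. But by the anomaly formula of \cite{BM}, evaluated for this example in \cite[\S6]{MV}, the logarithms of the two Ray-Singer metrics differ by a nonzero multiple of $\operatorname{Vol}(T^2)$.
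\end{proof}

\end{document}
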